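\documentclass[reqno,11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{{\sf X}}
\newcommand{\Y}{{\sf Y}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{{\rm e}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Reg}{\mathcal R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Test}{{\rm Test}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
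\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On the holonomy of $\sf RCD$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Berger's holonomy theorem on $\RCD(K,N)$ spaces, collapsed or not. It follows from a regularity theorem: if the holonomy algebra contains no matrix of rank two, then outside a closed negligible set the space is a real analytic Riemannian manifold. The condition on the algebra is sharp.
\end{abstract}

\tableofcontents

\section{Introduction}

The $\RCD$ condition grew out of the work of Sturm \cite{St} and Lott--Villani \cite{LV} and was formulated in \cite{AGS,Gi15}. It describes metric measure spaces that behave like Riemannian manifolds with a lower Ricci bound. Such spaces can be very irregular, even in finite dimension. Singular points may be dense \cite{OS}. In the collapsed case they may form a set of larger Hausdorff dimension than the regular points \cite{PW}, and it can happen that no open subset is a topological manifold \cite{HNW}.

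Nevertheless these spaces have a Levi-Civita connection \cite{Gi18}. Gigli and Pasqualetto \cite{GP} used it to define parallel transport along test plans. They proved that it is unique and isometric, and constructed it when the tangent module has a suitable base with bounded covariant derivative. Later, with Caputo \cite{CGP}, they constructed a parallel transport along flows of Sobolev vector fields on non-collapsed spaces.

\bigskip

On a smooth manifold, the main result on what parallel transport says about the geometry is the theorem of Berger \cite{Ber} and Simons \cite{Si}: an irreducible holonomy group belongs to a short list, unless the manifold is locally symmetric. Berger's and Simons' proofs rest on the curvature tensor and the Bianchi identities, that is, on three derivatives of the metric. It is thus unclear whether a space with dense singularities should obey any such restriction. We show that it does.

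Let $\X$ be an $\RCD(K,N)$ space of essential dimension $n$ and let $\Reg$ be its regular set. We say that $\X$ has \emph{holonomy in} a closed group $G\subset O(n)$ if, in some measurable orthonormal base, all parallel transports in the sense of \cite{GP} have matrices in $G$. A \emph{holonomy group} of $\X$ is a minimal such $G$. We call $G$ \emph{elliptic} if its Lie algebra contains no matrix of rank two. Our results are the following.
\begin{itemize}
\item[i)] \emph{Regularity} (Theorem \ref{thm:structure}). If $\X$ has holonomy in an elliptic group, then $\Reg$ is open and convex. It is a real analytic manifold, locally a product of Einstein manifolds, and $(\X,\sfd,\Ha^n)$ is a non-collapsed $\RCD$ space. For $SU(m)$, $Sp(k)Sp(1)$ with $k\geq2$, $G_2$ and $Spin(7)$, the singular set has codimension at least four away from the boundary. For every non-elliptic group, singular points can be dense (Remark \ref{rem:sharp}).
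\item[ii)] \emph{Berger's theorem} (Theorem \ref{thm:berger}). Suppose that the identity component $G^0$ of a holonomy group is irreducible. Then $G^0$ is $SO(n)$ or $U(n/2)$; or $\Reg$ is a smooth manifold with restricted holonomy $SU(n/2)$, $Sp(n/4)$, $Sp(n/4)Sp(1)$, $G_2$ or $Spin(7)$; or $\Reg$ is locally symmetric.
\item[iii)] \emph{Rigidity} (Theorem \ref{thm:berger}). If $G^0$ is irreducible and not transitive on the sphere, and $\X$ has no boundary, then $\X$ is isometric to the quotient of a symmetric space of rank at least two by a discrete group.
\item[iv)] \emph{Stability} (Proposition \ref{prop:stab}). Holonomy in $G$ passes to limits that preserve the dimension. Together with i), this gives an existence theorem for smooth metrics of special holonomy, in which the only curvature assumption is a lower Ricci bound (Corollary \ref{cor:smooth}).
\end{itemize}
Apart from Remark \ref{rem:sharp}, we do not study the geometry when the group is reducible and not elliptic. We prove that the holonomy group is unique up to conjugacy only in the setting of i). No general existence theorem for parallel transport is needed.

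\bigskip

The main step is an $\eps$-regularity theorem. Near a regular point take harmonic functions $u^1,\dots,u^n$ whose Gram matrix $Q=(\la\nabla u^a,\nabla u^b\ra)$ is at distance $\eps$ from the identity in $L^1$. Let $F$ be the array of components of a parallel tensor defining $G$. Then $Q$ and $F$ satisfy a first order system, and the rank condition makes its linearization elliptic, up to the choice of coordinates.

The difficulty is that Bochner's inequality only gives $\int|\Hess u|^2\leq C\eps$. So the quadratic terms of the system seem to be as large as the linear ones. We blow up at two different rates. Dividing by $\sqrt\eps$ shows that the quadratic terms are in fact $o(\eps)$. Dividing by $\eps$ then gives a solution of the linearized system, and a Campanato iteration can start. An arbitrary reference measure only contributes the Hessian of a semiconvex function to the linearization. This is why collapsed spaces need no separate treatment.

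\medskip

We end with some related work. For the trivial group, the closest result is the characterization of flat tori by Gigli and Rigoni \cite{GR}. For non-collapsed limits of \emph{smooth} manifolds with special holonomy, smoothness of the regular set and the codimension four estimate are known; see \cite{CC,CT} and, for the holonomy of limits with bounded Ricci curvature, \cite{SX}. There the Einstein equation is given on the approximating manifolds, whereas here there is neither an equation nor an approximation. Regularity of $\RCD$ spaces has also been obtained from a bound on the injectivity radius \cite{HZ}, and bi-Lipschitz charts at regular points of non-collapsed spaces are announced in \cite{OAI}; we use neither result. We borrow the use of harmonic coordinates from \cite{DK}, a truncation argument from \cite{BG}, and the way of deducing convexity from continuity of tangent cones from \cite{CN}. The smooth theorem of Berger is used, not reproved.

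\section{Some basic notions}

We use the calculus of \cite{Gi18}. Throughout, $(\X,\sfd,\mm)$ is an $\RCD(K,N)$ space with $N<\infty$ and ${\rm supp}\,\mm=\X$.

\subsection{Structure theory and calculus}

By \cite{MN,BS,GP2} there is an integer $n$, the \emph{dimension} of $\X$, with two properties: the tangent module has dimension $n$, and the set $\Reg$ of points at which every tangent cone is $\R^n$ has full measure. We assume $n\geq2$. The \emph{boundary} $\partial\X$ is the closure of the set of points having the half-space $\R^n_+$ as a tangent cone. We shall need the following facts.
\begin{itemize}
\item[(A)] Let $\gamma:[0,1]\to\X$ be a geodesic and let $s,t$ range in a compact subset of $(0,1)$. For small $r$, the pointed Gromov--Hausdorff distance between $B_r(\gamma_s)$ and $B_r(\gamma_t)$ is at most $Cr|s-t|^\alpha$, for some $\alpha>0$ \cite{De}. In particular $\{t\in(0,1):\gamma_t\in\Reg\}$ is closed in $(0,1)$.
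\item[(B)] An $\RCD(K,n)$ space with measure $\Ha^n$ is called non-collapsed. For these spaces volume is continuous under Gromov--Hausdorff convergence, and tangent cones, and more generally volume cones, are metric cones. The set $\mathcal S^k$ of points at which no tangent cone splits $\R^{k+1}$ has Hausdorff dimension at most $k$ \cite{DPG1,DPG2}. Absence of boundary in a ball passes to non-collapsed limits \cite{BNS}.
\end{itemize}

Let $\Test(\X)$ be the space of compactly supported Lipschitz functions $f\in D(\Delta)$ with $\Delta f\in L^\infty\cap W^{1,2}$. This is smaller than the class used in \cite{Gi18,GP}, but by heat flow regularization and cut-off it leads to the same Sobolev spaces of vector fields. There are cut-off functions in $\Test(\X)$ with scale invariant bounds on gradient and Laplacian \cite{MN}. Harmonic functions satisfy interior Lipschitz estimates \cite{Ji} and agree locally with test functions. If $v$ is harmonic, Bochner's inequality reads
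\begin{equation}\label{eq:bochner}
-\int\la\nabla|\nabla v|^2,\nabla\psi\ra\,\d\mm\geq2\int\psi\big(|\Hess v|^2+K|\nabla v|^2\big)\,\d\mm
\end{equation}
for bounded Sobolev functions $\psi\geq0$ compactly supported in the domain of $v$.

For an $n$-tuple $u=(u^1,\dots,u^n)$ of test or harmonic functions we put
\[
Q^{ab}:=\la\nabla u^a,\nabla u^b\ra,\qquad D_cw:=\la\nabla u^c,\nabla w\ra,\qquad \Gamma_c^{ab}:=\Hess u^a(\nabla u^c,\nabla u^b).
\]
We regard $Q$ and each $\Gamma_c$ as matrices. Locally $Q$ is bounded and Sobolev, and
\begin{equation}\label{eq:koszul}
2\Gamma_c^{ab}=D_cQ^{ab}+D_bQ^{ac}-D_aQ^{bc}.
\end{equation}
On $\{\det Q>0\}$ the $\nabla u^a$ form a base. There we define a matrix $\omega$ of $1$-forms by $\nabla_Z\nabla u^a=\sum_b\omega^{ab}(Z)\nabla u^b$, so that $\omega(\nabla u^c)=\Gamma_cQ^{-1}$.

\subsection{Test plans and parallel transport}

A \emph{Lipschitz test plan} is a probability measure $\pi$ on an equi-Lipschitz family of curves $[0,1]\to\X$ such that $(\e_t)_*\pi\leq C\mm$, where $\e_t(\gamma)=\gamma_t$. We recall some material from \cite[Sections 3 and 4.1]{GP}.

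A test vector field along $\pi$ is a finite sum of terms $\varphi(t)\mathbf 1_A\e_t^*v$, with $\varphi$ Lipschitz, $A$ a Borel set of curves and $v$ a test vector field on $\X$. Its convective derivative ${\rm D}_\pi$ is obtained by differentiating $\varphi$ in time and $v$ in the direction of the speed $\pi'_t$. The space $\mathscr H^{1,2}(\pi)$ is the closure of these fields for the norm $(\iint|V|^2+|{\rm D}_\pi V|^2\,\d t\,\d\pi)^{1/2}$. Its elements have a value $V_t\in\e_t^*L^2(T\X)$ at every time, and their scalar products satisfy the Leibniz rule. A \emph{parallel transport} is an element $V\in\mathscr H^{1,2}(\pi)$ with ${\rm D}_\pi V=0$.

Sobolev functions, and scalar products of elements of $\mathscr H^{1,2}(\pi)$, have absolutely continuous representatives along $\pi$-a.e.\ curve. We always use these. At each fixed time, including $0$ and $1$, they agree $\pi$-a.e.\ with the original quantities.

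\begin{lemma}\label{le:sob}
Let $w$ be a bounded Borel function with compact support and let $0\leq b\in L^2(\mm)$. Suppose that for every Lipschitz test plan $\pi$ concentrated on geodesics, and for $\pi$-a.e.\ $\gamma$, we have $w\circ\gamma\in W^{1,1}(0,1)$ and $|(w\circ\gamma)'|\leq b(\gamma)|\dot\gamma|$. Then $w\in W^{1,2}(\X)$.
\end{lemma}
\begin{proof}
Rajala's proof of the Poincar\'e inequality \cite{Ra} divides a ball into two halves at a median of $w$ and joins them by a geodesic plan with bounded densities. It therefore shows that the pair $(w,b)$ satisfies a local weak $(1,1)$-Poincar\'e inequality. Since $\mm$ is locally doubling, a multiple of the local maximal function of $b$ is a local Haj\l asz gradient of $w$. It lies in $L^2$, so $w$ is Sobolev \cite[Chapters 8 and 10]{HKST}.
\end{proof}

\subsection{Convergence}

Convergence of spaces is in the pointed measured Gromov--Hausdorff sense, after normalizing the measures. We use the stability theory of \cite{AH1,AH2}. Sequences bounded in $W^{1,2}$ of a ball are strongly precompact in $L^2$. Bounded sequences of harmonic functions subconverge locally uniformly and locally strongly in $W^{1,2}$. A harmonic function on the limit is, on smaller balls, a limit of harmonic functions. A test function on the limit is a strong $W^{1,2}$-limit of test functions with uniformly bounded supports, Lipschitz constants and Laplacians.

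\begin{lemma}\label{le:split}
Let $(\X_j,x_j)$ be $\RCD(-\kappa_j,N)$ spaces of dimension $n$, with $\kappa_j\to0$. Let $u_j:B_{R_j}(x_j)\to\R^n$ be harmonic, with $R_j\to\infty$, $u_j(x_j)=0$ and $\fint_{B_R(x_j)}|Q_j-I|\to0$ for every $R\geq1$. Then $\X_j$ converges to $\R^n$ with the Lebesgue measure, in such a way that $u_j$ converges locally uniformly to the identity.
\end{lemma}
\begin{proof}
Any limit is an $\RCD(0,N)$ space with $n$ harmonic functions whose gradients are orthonormal. By the functional splitting theorem \cite[Lemma 1.21]{ABS} it is $\R^n\times Z$, and these functions are the coordinates of the first factor. The dimension is lower semicontinuous \cite{Ki}, so $Z$ is a point.
\end{proof}

\section{The holonomy group}

\subsection{Definition and the holonomy principle}

\begin{definition}[Holonomy]\label{def:hol}
Let $G\subset O(n)$ be a closed subgroup. We say that $\X$ has \emph{holonomy in $G$} if there is an orthonormal base $E_1,\dots,E_n$ of $L^0(T\X)$ with the following property. Whenever $V_1,\dots,V_n$ are parallel transports along a Lipschitz test plan $\pi$ with $V_{i,0}=\e_0^*E_i$, we have
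\[
\big(\la V_{i,1},\e_1^*E_j\ra\big)_{ij}\in G\qquad\pi\text{-a.e.}
\]
A \emph{holonomy group} of $\X$ is a minimal closed subgroup in which $\X$ has holonomy.
\end{definition}

Every space has holonomy in $O(n)$, and decreasing chains of compact Lie groups stabilize. Hence holonomy groups exist. On a smooth manifold one recovers the closure of the usual holonomy group.

Every closed $G\subset O(n)$ is the stabilizer in $O(n)$ of a finite family of tensors. Indeed it is the stabilizer of a vector in some representation, and every representation embeds in a sum of tensor powers of $\R^n$. We fix such a family. To lighten the notation we write it as one tensor $\tau\in(\R^n)^{\otimes k}$; all formulas apply to each member of the family. The action of a matrix $M$ on a tensor $F$ is written $MF$, and the derived action of $A\in\mathfrak{gl}(n)$ is written $A\cdot F$. Thus the Lie algebra of $G$ is $\g=\{A\in\mathfrak{so}(n):A\cdot\tau=0\}$.

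A measurable tensor field $T$ on $\X$ has \emph{type $\tau$} if its components in some orthonormal base are those of $\tau$. For an $n$-tuple $u$ we put
\[
F^{a_1\dots a_k}:=T(\nabla u^{a_1},\dots,\nabla u^{a_k}).
\]
By polar decomposition, $Q^{-1/2}F\in O(n)\tau$ on $\{\det Q>0\}$.

\begin{definition}[Parallel tensors]\label{def:par}
A tensor field $T$ of type $\tau$ is \emph{parallel} if, for every $n$-tuple $u$ of test functions and every smooth $\chi$ compactly supported in the positive definite matrices, $\chi(Q)F\in W^{1,2}(\X)$ and
\begin{equation}\label{eq:par}
\d\big(\chi(Q)F\big)=F\,\d\big(\chi(Q)\big)+\chi(Q)\,\omega\cdot F.
\end{equation}
\end{definition}

This is the Leibniz rule expressing $\nabla T=0$, required only where the gradients are independent. By locality it also holds for harmonic $u$.

\begin{proposition}[Holonomy principle]\label{prop:principle}
$\X$ has holonomy in $G$ if and only if it carries a parallel tensor field of type $\tau$.
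\end{proposition}
\begin{proof}
Let $(E_i)$ be an orthonormal base and let $T$ have components $\tau$ in it. The condition in Definition \ref{def:hol} says that $\e_1^*T$ has components $\tau$ in the base $(V_{i,1})$. We show that this holds if and only if $T$ is parallel. Given $u$ and $\pi$, write $\omega_t:=(\e_t^*\omega)(\pi'_t)$.

\smallskip\noindent\textbf{Only if.} We localize the construction of \cite[Section 4.2]{GP}. Suppose first that, for some $\lambda>0$, along $\pi$-a.e.\ curve we have $Q\geq\lambda I$ at all times and $\int_0^1|\Hess u|^2(\gamma_t)\,\d t\leq1/\lambda$. Write $\nabla u^a=\sum_iM^{ai}E_i$. On each curve solve
\[
B_t'=-B_t\omega_t,\qquad B_0=M(\gamma_0)^{-1},
\]
and put $V_{i,t}:=\sum_aB_t^{ia}\e_t^*\nabla u^a$. The map $\gamma\mapsto B$ is Borel and bounded with values in $W^{1,2}(0,1)$. So it is a bounded pointwise limit of simple maps with values in Lipschitz functions. By dominated convergence $V_i\in\mathscr H^{1,2}(\pi)$ and ${\rm D}_\pi V_i=0$. The same holds for the restriction of $\pi$ to $[0,t]$. The assumption gives $F\circ\e_t=B_t^{-1}\tau$, and therefore
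\begin{equation}\label{eq:ode}
(F\circ\gamma)'=\omega_t\cdot(F\circ\gamma).
\end{equation}

For a general Lipschitz test plan, apply this to its restrictions to rational intervals and to the sets of curves on which the bounds above hold, with $\lambda$ rational. We obtain \eqref{eq:ode} on $\{t:\det Q(\gamma_t)>0\}$ for a.e.\ $\gamma$. Let $\beta$ be the right hand side of \eqref{eq:par}, which is in $L^2$. Then $w:=\chi(Q)F$ is absolutely continuous along a.e.\ curve, with derivative $(\e_t^*\beta)(\pi'_t)$. By Lemma \ref{le:sob}, $w\in W^{1,2}(\X)$. The form $\d w-\beta$ vanishes on the speed of every Lipschitz test plan. Taking the plans given by the regular Lagrangian flows of gradients of test functions \cite{AT}, we get $\d w=\beta$.

\smallskip\noindent\textbf{If.} Let $V_i$ be as in Definition \ref{def:hol}; they are orthonormal at all times. Choose test vector fields $V_i^l$ along $\pi$ converging to $V_i$. The Leibniz rule gives $\sup_t|W|^2\leq2\int_0^1(|W|^2+|{\rm D}_\pi W|^2)\,\d t$ along a.e.\ curve, for any $W\in\mathscr H^{1,2}(\pi)$. So, for a subsequence, the convergence is uniform along a.e.\ curve.

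Each $V_i^l$ is a combination with bounded coefficients of finitely many gradients, taken from a countable family $(\nabla f_\alpha)$. Hence along a.e.\ curve the continuous matrix $(\la\e_t^*\nabla f_\alpha,V_{i,t}\ra)$ has rank $n$ for every $t$. Near a given time choose $u^1,\dots,u^n$ among the $f_\alpha$ so that $P_t:=(\la\e_t^*\nabla u^a,V_{i,t}\ra)_{ai}$ is invertible. Then $Q=PP^{\top}$ and $P'=\omega_tP$, while \eqref{eq:par} gives \eqref{eq:ode}. So $P^{-1}F$, the array of components of $T$ in the base $(V_{i,t})$, is locally constant in $t$. It equals $\tau$ at time $0$, hence also at time $1$.
\end{proof}

\subsection{Stability}

\begin{proposition}\label{prop:stab}
Let $\X_j\to\X$ be $\RCD(K,N)$ spaces, all of dimension $n$, the limit included. If each $\X_j$ has holonomy in $G$, then so does $\X$. The same conclusion holds if the $\X_j$ are Riemannian manifolds with smooth tensor fields $T_j$ of type $\tau$ such that $\nabla T_j\to0$ in $L^2$.
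\end{proposition}
\begin{proof}
In the first case let $T_j$ be parallel of type $\tau$. Approximate an $n$-tuple $u$ of test functions on $\X$ by $n$-tuples $u_j$ with uniformly bounded supports, Lipschitz constants and Laplacians. Then $Q_j\to Q$ strongly in $L^2$ and the Hessians are bounded in $L^2$. So $Q_j$ and $\chi(Q_j)F_j$ are bounded in $W^{1,2}$.

Choose countably many $n$-tuples whose sets $\{\det Q>0\}$ cover $\X$ up to a negligible set. Along a subsequence $\chi(Q_j)F_j$ converges strongly for each of them and each $\chi$, and the limits have the form $\chi(Q)F$. On $\{\det Q>0\}$ the relations
\[
Q^{-1/2}F\in O(n)\tau,\qquad F^{(v)}=\big(\la\nabla v^a,\nabla u^b\ra\big)_{ab}\,Q^{-1}F
\]
pass to the limit, where $F^{(v)}$ is the array of components for any other $n$-tuple $v$. Hence the limits are the components of one tensor field $T$ of type $\tau$, and the convergence holds for every $n$-tuple.

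It suffices to check \eqref{eq:par} on the vectors $\nabla u^c$. By \eqref{eq:koszul} the resulting identity is linear in the $D_c(\chi(Q)F)$ and the $D_cQ$, which converge weakly in $L^2$. Its coefficients are bounded and converge strongly. So it passes to the limit. In the second case there is one more term, bounded by $C|\nabla T_j|$, which disappears in the limit.
\end{proof}

\section{Regularity near regular points}

In this section $G$ is elliptic. Identifying $\mathfrak{so}(n)$ with $\Lambda^2\R^n$, this means that
\begin{equation}\label{eq:ell}
\xi\wedge v\in\g\quad\Longrightarrow\quad\xi\wedge v=0\qquad\text{for all }\xi,v\in\R^n.
\end{equation}
Constants depend only on $N$ and $\tau$. Balls $B_r$ without a centre are Euclidean and centred at $0$.

\subsection{The linearized problem}

For a field $h$ of symmetric matrices on an open subset of $\R^n$, define the distributions
\[
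\gamma_c^{ab}:=\tfrac12\big(\partial_ch^{ab}+\partial_bh^{ac}-\partial_ah^{bc}\big),\qquad R_{cd}:=\partial_c\gamma_d-\partial_d\gamma_c.
\]
Explicitly,
\begin{equation}\label{eq:R}
2R^{ab}_{cd}=\partial_b\partial_ch^{ad}-\partial_a\partial_ch^{bd}-\partial_b\partial_dh^{ac}+\partial_a\partial_dh^{bc}.
\end{equation}
In particular each $R_{cd}$ is a skew matrix, and $R^{ab}_{cd}=R^{cd}_{ab}$.

\begin{lemma}\label{le:linear}
Let $\|h\|_{L^1(B_{1/2})}\leq1$. Suppose that on $B_{1/2}$, in the sense of distributions:
\begin{itemize}
\item[\rm(a)] $R_{cd}$ takes values in $\g$ for all $c,d$;
\item[\rm(b)] $\dive h$ is a gradient;
\item[\rm(c)] $\Delta h\geq-I$ as quadratic forms.
\end{itemize}
Then $\|h\|_{C^{0,3/4}(B_{1/4})}\leq C$.
\end{lemma}
\begin{proof}
Fix $a,b$. The $2$-form $(R^{ab}_{cd})_{cd}$ is closed by definition. By (a) and the symmetry in pairs it takes values in $\g$. On $\g$-valued $2$-forms the operator $\d$ has injective symbol: if $\xi\neq0$ and $\xi\wedge\alpha=0$, then $\alpha=\xi\wedge v$ for some $v$, and \eqref{eq:ell} gives $\alpha=0$. By the interior estimates for elliptic systems with constant coefficients, $R$ is smooth and $|R|\leq C$ on $B_{2/5}$.

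Write $\dive h=\nabla\sigma$ and $f:=2\sigma-\tr h$. Contracting \eqref{eq:R} gives
\begin{equation}\label{eq:lap}
\Delta h^{bd}=\partial_b\partial_df-2\sum_aR^{ab}_{ad}.
\end{equation}
By (c), $f+C|y|^2$ is convex on $B_{2/5}$. Testing \eqref{eq:lap} with a cut-off function bounds the mass of its Hessian on smaller balls. After subtracting an affine function from $f$, we thus have $|\nabla f|\leq C$ on $B_{1/3}$. Now \eqref{eq:lap} and the Calder\'on--Zygmund estimates bound $h$ in $W^{1,p}(B_{1/4})$ for every $p<\infty$.
\end{proof}

\subsection{Decay of the excess}

For a harmonic $n$-tuple $u$, let $Q_{x,r}$ be the mean of $Q$ on $B_r(x)$, and put
\[
\mathcal E(x,r):=\fint_{B_r(x)}|Q-Q_{x,r}|\,\d\mm.
\]

\begin{proposition}\label{prop:decay}
There are $\theta,\delta\in(0,1/4)$ with the following property. Let $\X$ be an $\RCD(-\kappa,N)$ space of dimension $n$ with holonomy in $G$, where $0\leq\kappa\leq\delta$. Let $u:B_{1/\delta}(x)\to\R^n$ be harmonic, with $\fint_{B_r(x)}|Q-I|\leq\delta$ for all $r\in[1,1/\delta]$. Then
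\[
\mathcal E(x,\theta)\leq\theta^{1/2}\big(\mathcal E(x,1)+\kappa\big).
\]
\end{proposition}
\begin{proof}
The number $\theta$ is chosen at the end, and no constant below depends on it. Suppose that there are counterexamples $(\X_j,x_j,u_j)$ with $\delta_j\to0$. Then $\eps_j:=\mathcal E(x_j,1)+\kappa_j$ is positive and tends to $0$. We mostly omit the index $j$.

Compose $u$ with an affine map so that $u(x)=0$ and $Q_{x,1}=I$. This changes the excess by factors tending to $1$. By Lemma \ref{le:split}, $\X_j\to\R^n$ and $u_j$ converges to the identity. Also $|\nabla u|\leq C$ on $B_1(x)$. Put $h_j:=(Q-I)/\eps$, which is bounded in $L^1(B_1(x))$. Let $B:=B_{1/2}(x)$ and write $\|\cdot\|_p$ for the norm of $L^p(B)$.

\smallskip\noindent\textbf{Step 1: a priori estimates.} Apply \eqref{eq:bochner} to $v=\xi\cdot u$, for a unit vector $\xi$, with a cut-off function $\varphi$ equal to $1$ on $B_{3/4}(x)$. The left hand side equals $\int(|\nabla v|^2-1)\Delta\varphi$. Hence
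\begin{equation}\label{eq:hess}
\int_{B_{3/4}(x)}|\Hess u|^2\,\d\mm\leq C\eps.
\end{equation}
Let $z:=h_j(\xi,\xi)$. If $\psi$ is a bounded Sobolev function supported in $B_{3/4}(x)$, we may use $\|\psi\|_\infty\varphi\pm\psi$ in \eqref{eq:bochner}. This gives $|\int\la\nabla z,\nabla\psi\ra|\leq C\|\psi\|_\infty$.

For $l>0$ let $z_l$ be the truncation of $z$ at the levels $\pm l$. Choose $\psi=\varphi_1z_l$, with $\varphi_1$ a cut-off function equal to $1$ on $B$ and supported in $B_{3/4}(x)$. We have $z_l\nabla z=\nabla\Psi_l(z)$ for a function with $|\Psi_l(z)|\leq l|z|$. So
\[
\int\varphi_1|\nabla z_l|^2\leq Cl+\int\Psi_l(z)\Delta\varphi_1\leq Cl.
\]
Also $\|z_l\|_2^2\leq l\|z\|_1\leq Cl$. The Sobolev inequality gives $\|z_l\|_q\leq C\sqrt l$ for some $q>2$, whence $\mm(B\cap\{|z|>l\})\leq Cl^{-q/2}$. Therefore $h_j$ is bounded in $L^p(B)$ for some $p\in(1,2)$. The truncations are precompact in $L^2$, so along a subsequence
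\begin{equation}\label{eq:strong}
h_j\to h\quad\text{strongly in }L^1\text{ on }B,\qquad\|h\|_{L^1(B_{1/2})}\leq C.
\end{equation}
Since $Q$ is bounded, we also obtain
\begin{equation}\label{eq:small}
\|Q-I\|_2^2\leq C\|Q-I\|_p^p\leq C\eps^p=o(\eps).
\end{equation}

\smallskip\noindent\textbf{Step 2: the equations for the metric.} For $w\in L^1(B)$ define a distribution on $B_{1/2}\subset\R^n$ by $[w](\phi):=\int_B\phi(u)w\,\d\mm$. Identities and estimates between such distributions are understood after testing with a fixed $\phi\in C^\infty_c(B_{1/2})$, for $j$ large. Then $\phi(u)$ has compact support in $B$. For bounded Sobolev $w$, harmonicity gives $\int_BD_c(\phi(u)w)=0$, that is,
\begin{equation}\label{eq:push}
[D_cw]=\sum_b\partial_b[Q^{bc}w]=\partial_c[w]+O\big(\|Q-I\|_2\|w\|_2\big).
\end{equation}
Take $w=Q-I$. By \eqref{eq:koszul}, \eqref{eq:strong} and \eqref{eq:small},
\begin{equation}\label{eq:gamma}
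\eps^{-1}[\Gamma_c]\to\gamma_c,
\end{equation}
where $\gamma_c$ is associated with $h$ as above. Taking $w=1$ in the first equality of \eqref{eq:push} gives $\dive[h_j]=-\eps^{-1}\nabla[1]$. So $\dive h$ is curl free, hence a gradient.

Finally $\Delta(\phi(u))=\sum Q^{ab}(\partial_a\partial_b\phi)(u)$. Using $\phi(u)$, with $\phi\geq0$, in \eqref{eq:bochner} and recalling \eqref{eq:small}, we get $\Delta h\geq-CI$.

\smallskip\noindent\textbf{Step 3: the equation for the holonomy.} Let $T$ be parallel of type $\tau$. Fix $\chi$ equal to $1$ near $I$. Let $\bar F$ be the mean of $\chi(Q)F$ on $B$ and put $w:=\chi(Q)F-\bar F$. Formula \eqref{eq:par} gives
\[
|\nabla w|\leq C|\Hess u|,\qquad|D_cw-\Gamma_c\cdot\bar F|\leq C|\Hess u|\big(|Q-I|+|w|\big).
\]
By \eqref{eq:hess} and the Poincar\'e inequality, $w/\sqrt\eps$ is bounded in $W^{1,2}(B)$. The distance of $\chi(Q)F$ from $O(n)\tau$ is at most $C|Q-I|$. So a subsequence of $\bar F$ converges to a point of $O(n)\tau$, and after a fixed rotation of $\R^n$ we may assume that this point is $\tau$. From \eqref{eq:push}, \eqref{eq:hess} and \eqref{eq:small} we obtain
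\begin{equation}\label{eq:key}
\partial_c[w]=[\Gamma_c]\cdot\bar F+O\big(\sqrt\eps\,\|w\|_2\big)+o(\eps).
\end{equation}

We use this formula twice. By \eqref{eq:gamma} its right hand side is $O(\eps)$. So any strong $L^2$-limit of $w/\sqrt\eps$ has zero gradient. It also has zero mean, and thus vanishes. By compactness, $\|w\|_2=o(\sqrt\eps)$.

Now divide \eqref{eq:key} by $\eps$. We find $\eps^{-1}\partial_c[w]\to\gamma_c\cdot\tau$. A limit of gradients is curl free, so $R_{cd}\cdot\tau=0$. As $R_{cd}$ is skew, it takes values in $\g$.

\smallskip\noindent\textbf{Step 4: conclusion.} Lemma \ref{le:linear} applies to $h/C$. Hence the mean oscillation of $h$ on $B_\theta$ is at most $C\theta^{3/4}$. By \eqref{eq:strong} and the choice of the sequence, it is at least $\theta^{1/2}$. This is a contradiction if $\theta$ was fixed small enough.
\end{proof}

\subsection{Analytic charts}

\begin{theorem}[$\eps$-regularity]\label{thm:epsreg}
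There is $\eps=\eps(N,\tau)>0$ with the following property. Let $\X$ be an $\RCD(-\eps,N)$ space of dimension $n$ with holonomy in $G$. Suppose that $(\X,\sfd,p)$ is $\eps$-close to $(\R^n,0)$ in the pointed Gromov--Hausdorff distance. Then $B_1(p)\subset\Reg$, and $B_1(p)$ is locally isometric to a real analytic Riemannian manifold. On it $\mm$ has a positive continuous density, test functions are locally in $W^{2,2}$, and their Hessian is the Riemannian one.
\end{theorem}
\begin{proof}
Consider a sequence of such spaces with $\eps_j\to0$. It suffices to prove the conclusion for large $j$. By the splitting theorem the normalized measures converge to the Lebesgue measure. Approximating the Euclidean coordinates, we obtain harmonic maps $u=u_j$ as in Lemma \ref{le:split}.

\smallskip\noindent\textbf{Step 1: iteration.} Let $x\in B_{10}(p)$. If Proposition \ref{prop:decay} applies at the scales $1,\theta,\dots,\theta^{i-1}$, then
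\[
\mathcal E(x,\theta^l)\leq\theta^{l/2}\big(\mathcal E(x,1)+2\eps_j\big)\qquad\text{for }l\leq i.
\]
Summing these bounds and using the doubling property, we get $\fint_{B_r(x)}|Q-I|\leq\eta_j$ for $r\in[\theta^i,1/\delta]$, where $\eta_j\to0$ does not depend on $i$ or $x$. So for large $j$ the proposition applies at the scale $\theta^i$ too. By induction the bounds hold at all scales.

By Campanato's criterion, $Q\in C^{0,1/2}$ on $B_5(p)$, and it is uniformly close to $I$ there. Arguing as for \eqref{eq:hess} we get $\fint_{B_r(x)}|\Hess u|^2\leq Cr^{-3/2}$. Since now $\chi(Q)=1$, we have $|\nabla F|\leq C|\Hess u|$. Hence $F\in C^{0,1/4}$ on $B_4(p)$.

\smallskip\noindent\textbf{Step 2: $u$ is a chart.} By Step 1 and Lemma \ref{le:split}, $u:B_r(x)\to B_r(u(x))$ is an $\eta_j'r$-Gromov--Hausdorff approximation for all $x\in B_{10}(p)$ and $r\leq10$, with $\eta'_j\to0$. Taking $r$ comparable to the distance between two points shows that $u$ is bi-Lipschitz on $B_4(p)$.

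It is also open. Indeed, given $y$ close to $u(x)$, the approximation property produces points $x_0=x,x_1,\dots$ with
\[
|u(x_{i+1})-y|\leq\tfrac12|u(x_i)-y|,\qquad\sfd(x_i,x_{i+1})\leq2|u(x_i)-y|.
\]
They converge to a preimage of $y$ close to $x$.

From now on $j$ is fixed and we work in this chart. Lemma \ref{le:split}, applied to $Q(y)^{-1/2}u$ at scales tending to zero, shows that $\sfd(y,z)/|Q(y)^{-1/2}(y-z)|\to1$ locally uniformly as $|y-z|\to0$. Since $\sfd$ is a length distance, it is locally the distance of the Riemannian metric $g:=Q^{-1}$.

\smallskip\noindent\textbf{Step 3: the measure.} Harmonicity of $u$ says that $\int\sum Q^{ab}\partial_b\phi_a\,\d\mm=0$ for smooth compactly supported $\R^n$-valued $\phi$. Take $\phi=Q(y)^{-1}Z$, with $Z$ supported in a small Euclidean ball $B_r(y)$. This gives
\[
\Big|\int\dive Z\,\d\mm\Big|\leq Cr^{1/2}\|DZ\|_\infty\,\mm(B_r(y)).
\]
Let $\psi_r$ be a standard mollifier and $\rho_r:=\psi_r*\mm$. For $Z(z)=r^{-1}(z-y)\psi_r(z-y)$ we have $\dive Z=-\partial_r\psi_r$. By the doubling property, $|\partial_r\rho_r|\leq Cr^{-1/2}\rho_r$. So $\log\rho_r$ converges locally uniformly as $r\to0$, and $\mm$ has a positive continuous density.

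The local Sobolev spaces of $\X$ are therefore the Euclidean ones, and $D_c=\sum_bQ^{cb}\partial_b$. In particular $g\in W^{1,2}_{loc}$. If $f$ is a test function, then the $D_cf$ are bounded and Sobolev, so $f\in W^{2,2}_{loc}$. Its Hessian on $\X$ is determined by Koszul's formula, hence it is the Hessian for $g$. Thus \eqref{eq:par} says that $T$ has zero covariant derivative for $g$.

\smallskip\noindent\textbf{Step 4: analyticity.} Near a given point choose coordinates that are harmonic for the unweighted Laplacian of $g$. They exist and are $C^{1,1/2}$ by Schauder theory. They are in $W^{2,2}$ by difference quotients, since their gradients are bounded and $g\in W^{1,2}$. So in the new coordinates the components $Q$ of the inverse metric and $F$ of $T$ still belong to $C^{0,1/4}\cap W^{1,2}$. They solve
\begin{equation}\label{eq:system}
D_cF=(\Gamma_cQ^{-1})\cdot F,\qquad\sum_{b,c}(Q^{-1})_{bc}\Gamma^{ab}_c=0,
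\end{equation}
with $\Gamma_c$ given by \eqref{eq:koszul}. For $U=(Q,F)$ this is a system $\sum_cL^c(U)\partial_cU=0$ with analytic coefficients. After a linear change of coordinates, $U=(I,\tau)$ at the given point.

We claim that the symbol at this point is injective. Suppose that it annihilates $(\dot Q,\dot F)$ for a unit covector $\xi$. Then
\[
\xi_c\dot F=\dot\Gamma_c\cdot\tau,\qquad\dot Q\xi=\tfrac12(\tr\dot Q)\xi,\qquad\text{where }2\dot\Gamma_c^{ab}=\xi_c\dot Q^{ab}+\xi_b\dot Q^{ac}-\xi_a\dot Q^{bc}.
\]
Contract the first equation with $v\perp\xi$. This gives $(\xi\wedge\dot Qv)\cdot\tau=0$, so $\dot Qv$ is a multiple of $\xi$ by \eqref{eq:ell}. The second equation gives $\dot Qv\perp\xi$. So $\dot Q$ vanishes on $\xi^\perp$, and $\tr\dot Q=\dot Q(\xi,\xi)=\frac12\tr\dot Q$. Hence $\dot Q=0$, and then $\dot F=0$.

Apply to \eqref{eq:system} the formal adjoint of $\sum_cL^c(I,\tau)\partial_c$. We get a second order system in divergence form for $U$. Its coefficients are H\"older continuous and satisfy the Legendre--Hadamard condition near the point. Schauder estimates and a bootstrap give $U\in C^\infty$, and then $U$ is real analytic \cite[Chapter 6]{Mo}. The charts so obtained are compatible, because local isometries between analytic Riemannian manifolds are analytic.
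\end{proof}

\section{Geometry of spaces with restricted holonomy}

A \emph{plane rotation} is an element of $SO(n)$ whose fixed space has codimension two. By Lemma \ref{le:alg}, the groups $SU(m)$, $Sp(k)Sp(1)$ with $k\geq2$, $G_2$ and $Spin(7)$ contain none. In particular they are elliptic.

\subsection{Global structure}

\begin{theorem}[Regularity]\label{thm:structure}
Let $\X$ be an $\RCD(K,N)$ space of dimension $n$ with holonomy in an elliptic group $G$. Then:
\begin{itemize}
\item[\rm(a)] $\Reg$ is open. It is a real analytic Riemannian manifold, on which $\mm$ has a positive continuous density. A geodesic that meets $\Reg$ has all its interior points in $\Reg$.
\item[\rm(b)] The holonomy group of $\X$ is unique up to conjugacy, and is the closure of the Riemannian holonomy group $\Hol(\Reg)$. Locally $\Reg$ is a product of Einstein manifolds.
\item[\rm(c)] For some $K'$, $(\X,\sfd,\Ha^n)$ is a non-collapsed $\RCD(K',n)$ space with holonomy in $G$.
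\item[\rm(d)] The set $\X\setminus(\Reg\cup\partial\X)$ has Hausdorff dimension at most $n-2$. If $G\subset SO(n)$ and $G$ contains no plane rotation, it has dimension at most $n-4$.
\end{itemize}
\end{theorem}
\begin{proof}
\textbf{(a)} Apply Theorem \ref{thm:epsreg} at a small scale around each point of $\Reg$. Along a geodesic, the set of interior times spent in $\Reg$ is then open, and it is closed by (A). In particular $\Reg$ is connected and $\X$ is its completion.

\smallskip\noindent\textbf{(b)} A parallel tensor field on $\X$, of any type, restricts to a Sobolev tensor field on $\Reg$ with zero covariant derivative. So it is parallel there in the classical sense. Conversely, let $T$ be classically parallel on $\Reg$. Then $\chi(Q)F$ is locally Sobolev on $\Reg$ and satisfies \eqref{eq:par} there, with right hand side in $L^2(\mm)$. For a test plan concentrated on geodesics, a.e.\ curve has its endpoints in $\Reg$, and so lies in $\Reg$. By Lemma \ref{le:sob}, $T$ is parallel on $\X$. Proposition \ref{prop:principle} now gives the first claim.

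Since $\Reg$ is connected and analytic, its restricted holonomy group is the holonomy group of any small ball. By the local theorems of de Rham and Berger \cite[Chapter 10]{Bes}, such a ball is a product of a flat factor and of irreducible factors. Each irreducible factor is locally symmetric or has holonomy in Berger's list. The groups $SO(l)$ and $U(l)$ are excluded by \eqref{eq:ell}. In all the remaining cases the factor is Einstein.

\smallskip\noindent\textbf{(c)} By (b) the Ricci tensor of $\Reg$ is parallel, so ${\rm Ric}\geq K'$ for some $K'$. Extend the Riemannian measure $\vol$ by zero to $\X$. Any two points of $\Reg$ are joined by a minimizing geodesic in $\Reg$. So Bishop's inequality holds, and $\vol$ is finite on bounded sets.

Take two absolutely continuous probability measures with compact supports in $\Reg$. By (a) and properness, the geodesics joining the supports fill a compact subset of $\Reg$. Enlarge the metric outside a neighbourhood of this set so that $\Reg$ becomes complete. This changes neither the distances nor the geodesics between the supports. The Riemannian proof of the ${\sf CD}(K',n)$ inequality \cite[Part II, Theorem 1.7]{St} uses the Ricci bound only along these geodesics, so it applies. General marginals follow by approximation and lower semicontinuity of the entropy. The space is infinitesimally Hilbertian because $\Reg$ is open and has full measure. So $(\X,\sfd,\vol)$ is $\RCD(K',n)$.

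By Bishop--Gromov, $\vol(B_r(x))\geq cr^n$ locally uniformly. Hence $\Ha^n(\X\setminus\Reg)=0$ and $\vol=\Ha^n$. The argument in (b) shows that this space has holonomy in $G$.

\smallskip\noindent\textbf{(d)} The first claim follows from (c) and (B). Let $\Y$ be a tangent cone, or an iterated tangent cone, at a point outside $\partial\X$. It has no boundary by (B), and it has holonomy in $G$ by Proposition \ref{prop:stab}. If $\Y$ is the product of $\R^{n-2}$ and a flat cone of angle $\vartheta<2\pi$, then (b), applied to $\Y$, shows that
\begin{equation}\label{eq:angle}
G\text{ contains a plane rotation of angle }\vartheta.
\end{equation}
Assume now that $G\subset SO(n)$ contains no plane rotation. Then every such $\Y$ which splits $\R^{n-2}$ is $\R^n$. If $\Y=\R^{n-3}\times C(\Sigma)$, it follows that $\Y$ is smooth away from $\R^{n-3}\times\{0\}$. Its Ricci tensor is parallel, hence zero by scaling. So $C(\Sigma)$ is flat away from the vertex, and $\Sigma$ is the round $S^2$ or $\R P^2$. The second case is excluded because $G\subset SO(n)$. Thus $\X\setminus(\Reg\cup\partial\X)\subset\mathcal S^{n-4}$.
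\end{proof}

\begin{remark}[Sharpness]\label{rem:sharp}
If $G$ is not elliptic, it contains a conjugate of the standard $SO(2)$. Let $\Sigma$ be a closed convex surface with a dense set of conical points \cite{OS}, and approximate it by smooth convex surfaces. By Proposition \ref{prop:stab}, $\Sigma\times\R^{n-2}$ has holonomy in $G$. Its singular points are dense. So holonomy in $G$ forces $\Reg$ to be open \emph{if and only if} $G$ is elliptic. The bounds in (d) are attained by $\R^{n-2}\times(\R^2/\pm1)$ and $\R^{n-4}\times(\R^4/\pm1)$.
\end{remark}

We record a consequence for smooth manifolds. For $G=G_2$ it may be compared with Joyce's existence theorem \cite{Jo}, which is quantitative but assumes bounds on the full curvature tensor and the injectivity radius.

\begin{corollary}\label{cor:smooth}
Let $G$ be elliptic. There is $\eps_0=\eps_0(\tau)>0$ such that for all $D>0$ and $r\in(0,\eps_0)$ there is $\eta>0$ with the following property. Let $M$ be a closed Riemannian $n$-manifold with ${\rm Ric}\geq-(n-1)$ and diameter at most $D$, in which every ball of radius $r$ has at least $1-\eps_0$ times the Euclidean volume. If $M$ carries a smooth tensor field $T$ of type $\tau$ with $\int_M|\nabla T|^2\leq\eta$, then $M$ admits a smooth metric with holonomy in $G$.
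\end{corollary}
\begin{proof}
Take a sequence of such manifolds with $\eta\to0$. A subsequence converges to a non-collapsed space $\X$, which has holonomy in $G$ by Proposition \ref{prop:stab}. If $\eps_0$ is small, Bishop--Gromov and volume rigidity \cite{DPG2} show that all tangent cones of $\X$ are close to $\R^n$. By Theorem \ref{thm:epsreg}, $\X$ is a smooth closed Riemannian manifold. All but finitely many manifolds of the subsequence are diffeomorphic to it \cite[Theorem A.1.12]{CC}.
\end{proof}

\subsection{The locally symmetric case}

In this subsection $G$ is elliptic and \emph{every plane rotation in $G$ has angle $\pi$}. Let $\mathcal C$ be the class of non-collapsed $\RCD$ spaces of dimension $n$, without boundary, with holonomy in $G$ and with locally symmetric regular set. For $\Y\in\mathcal C$ let $S$ be the simply connected symmetric space on which $\Reg$ is modelled. Isometric charts with values in $S$ can be continued along paths in $\Reg$. Continuation along a loop defines an isometry of $S$, the \emph{monodromy} of the loop.

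A \emph{blow-up} of $\Y$ at $y$ is a pointed limit of $(\Y,r_j^{-1}\sfd,y_j)$ with $r_j\to0$ and $y_j\to y$. By Theorem \ref{thm:epsreg}, a regular point of a blow-up is not a limit of singular points. Away from the singular points the curvature is parallel and tends to zero, and the volume does not collapse. So there the convergence is smooth and the limit is flat. It follows that the singular sets converge to the singular set of the blow-up. By (B) and Proposition \ref{prop:stab}, blow-ups belong to $\mathcal C$.

Put $E:=\R^{n-2}\times(\R^2/\pm1)$. We call $x\in\Y$ an \emph{edge point} if near $x$ the space is isometric to $S/\sigma$, where $\sigma$ is an isometry that fixes the point corresponding to $x$ and whose differential there is a plane rotation of angle $\pi$.

\begin{lemma}\label{le:edge}
Let $\Y\in\mathcal C$ have $E$ as a tangent cone at $x$. Suppose that, at all points near $x$, every blow-up which is a cone with vertex at the base point is a quotient of $\R^n$ by a finite subgroup of $O(n)$. Then $x$ is an edge point.
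\end{lemma}
\begin{proof}
\textbf{Step 1.} We show that every blow-up at $x$ along singular points $y_j$ is $E$. By assumption the volume density at $y_j$ is at most $1/2$, and the density at $x$ is $1/2$. By Bishop--Gromov, the volume ratio of $B_r(y_j)$ tends to $1/2$ as $r\to0$ and $j\to\infty$. So the blow-up is a cone of density $1/2$, hence one of the finitely many spaces $\R^l\times(\R^{n-l}/\pm1)$.

Choose $s_j\geq r_j$ tending to $0$ such that $(\Y,s_j^{-1}\sfd,y_j)\to E$. The spaces $(\Y,r^{-1}\sfd,y_j)$ depend continuously on $r\in[r_j,s_j]$ and stay uniformly close to this finite family. Hence the blow-up is $E$.

\smallskip\noindent\textbf{Step 2.} Let $\varrho$ be the distance from the singular set. For $q\in\Reg$ near $x$, Step 1 shows that $(\Y,\varrho(q)^{-1}\sfd,q)$ is close to $E$, based at distance one from the axis. The closeness is smooth on large compact parts of the regular set of $E$. That set has fundamental group $\mathbb Z$. Its generators give a class of loops at $q$, defined up to inversion, which we call the meridian. Let $\sigma$ be its monodromy. In a chart, $\{\sigma,\sigma^{-1}\}$ is locally constant in $q$.

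Move $q$ along a shortest geodesic $q_t$ to the singular set, continuing the chart. In $S$ we obtain a geodesic ending at a point $\bar y$, and $\sigma$ does not change. By Step 1, $\sfd_S(q_t,\sigma q_t)/\varrho(q_t)\to2$, and parallel transport around the meridian tends to a plane rotation of angle $\pi$. Hence $\sigma$ fixes $\bar y$, its differential there is such a rotation, and it reverses the geodesic. Thus $\sigma$ is an involution. Near $\bar y$ its fixed set $A$ has codimension two, and in the chart
\[
\varrho(q)=\tfrac12\sfd_S(q,\sigma q)=\sfd_S(q,A).
\]
In particular $\varrho$ is smooth on $\Reg$ near $x$, and its gradient lines develop to the geodesics normal to $A$.

\smallskip\noindent\textbf{Step 3.} For small $r$, consider the part of $\Y$ that corresponds, at scale $r$ around $x$, to $\{(z,\zeta)\in E:|z|<10,\ 1/10<|\zeta|<10\}$. Its fundamental group is generated by the meridian, so it has a local isometry to $S/\sigma$. After rescaling, this map converges to the inclusion in $E$ as $r\to0$. So it is injective on a slightly smaller set.

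Let $\Sigma\subset S/\sigma$ consist of the points at distance $r$ from $A$ which lie over the ball of $A$ of radius $5r$ centred at the point corresponding to $z=0$. We have identified $\Sigma$ with a part of $\{\varrho=r\}$. Follow the gradient lines inwards on both sides. By Step 2 this extends the identification to an injective local isometry from the tube bounded by $\Sigma$, with $A$ removed, into $\Reg$.

The image contains $\Reg\cap B_r(x)$. Indeed the outward gradient line from such a point reaches $\{\varrho=r\}$ inside $B_{2r}(x)$, hence at a point of $\Sigma$. Since $\Reg$ is convex and dense, we conclude by passing to completions.
\end{proof}

\begin{lemma}\label{le:develop}
Let $\Y\in\mathcal C$, let $\mathcal O$ be the open set of regular and edge points, and put $Z:=\Y\setminus\mathcal O$. If $\Ha^{n-2}(Z)=0$, then $\Y$ is isometric to $S/\Lambda$ for a discrete group $\Lambda$ of isometries.
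\end{lemma}
\begin{proof}
The set $\mathcal O$ is a Riemannian orbifold, and its geodesic flow preserves the Liouville measure where it is defined. For $p\in\Reg$ let $\Omega_p\subset T_p\Reg$ be the domain of the orbifold exponential map. It is open and star-shaped.

\smallskip\noindent\textbf{Step 1.} We claim that the segment $[v,w]$ lies in $\Omega_p$ for a.e.\ $(p,v,w)$. Fix $R>1$ and consider only triples with $p$ in a fixed ball, $\sfd(p,Z)\geq1/R$ and $|v|,|w|\leq R$. Put
\[
\Sigma(s,t):=\exp_p\big(s((1-t)v+tw)\big).
\]
Suppose that $[v,w]\not\subset\Omega_p$. Then there is a maximal $s^*\in[R^{-2},1]$ such that $\Sigma$ is defined on $[0,s^*)\times[0,1]$. Since the curvature is bounded, $\Sigma$ is Lipschitz there, with a constant depending only on $R$ and $S$. Its continuous extension takes a value in $Z$.

Cover the relevant bounded part of $Z$ by small balls $B_{r_i}(z_i)$ with $\sum r_i^{n-2}\leq\eta$. Put $\phi:=\sum r_i^{-2}\mathbf 1_{B_{2r_i}(z_i)}$, so that $\int\phi\,\d\Ha^n\leq C\eta$. By the Lipschitz bound, every triple as above satisfies $\iint\phi(\Sigma(s,t))\,\d s\,\d t\geq c>0$, the integral being over the part of $[0,1]^2$ where $\Sigma$ is defined. For fixed $(s,t)$, Liouville's theorem shows that the image of $\d p\,\d v\,\d w$ under $\Sigma(s,t)$ is at most $C\Ha^n$. So these triples have measure at most $C\eta$. The claim follows as $\eta\to0$.

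\smallskip\noindent\textbf{Step 2.} Fix $p$ such that almost every segment lies in $\Omega_p$. Use a chart to identify $T_p\Reg$ with $T_oS$. Put $\Phi:=\exp_p\circ\exp_o^{-1}$, outside the cut locus of $o$ and where this is defined. Let $\Omega\subset S$ be the open set where $\Phi$ is defined and takes values in $\Reg$. By Cartan's theorem, $\Phi:\Omega\to\Reg$ is a local isometry.

The complement of $\Omega$ has three parts. The first is the cut locus of $o$. As $S$ is simply connected, it consists of conjugate points \cite{Cr}, and so has codimension at least two \cite[Chapter VII, \S3]{He}. The second is avoided by almost all segments in normal coordinates, by Step 1. The third is the preimage of the edge points, a submanifold of codimension two. Hence $\Omega$ is dense, and intersecting a connected open subset of $S$ with $\Omega$ preserves both its connectedness and its intrinsic distance. In particular $\Phi$ extends to a $1$-Lipschitz map $S\to\Y$.

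\smallskip\noindent\textbf{Step 3.} Let $\Omega':=\Phi^{-1}(\Reg)\supset\Omega$. A small ball $U$ around a point of $\Omega'$ is mapped into a chart. On the connected dense set $U\cap\Omega$, the map $\Phi$ agrees in this chart with one isometry of $S$. So $\Phi:\Omega'\to\Reg$ is a local isometry. Rectifiable paths lift, because $S$ is complete and $\Phi$ is continuous. Hence it is a covering.

If $a,b\in\Omega'$ and $\Phi(a)=\Phi(b)$, there is an isometry $\lambda$ of $S$ with $\lambda a=b$ and $\Phi\circ\lambda=\Phi$ near $a$. The identity extends to the connected dense set $\Omega'\cap\lambda^{-1}\Omega'$, and so to $S$. The group $\Lambda:=\{\lambda:\Phi\circ\lambda=\Phi\}$ is discrete, because $\Phi$ is locally injective on $\Omega'$. We have shown that $\Reg=\Omega'/\Lambda$. Passing to completions gives $\Y=S/\Lambda$.
\end{proof}

\begin{proposition}\label{prop:orbifold}
Every $\Y\in\mathcal C$ is isometric to $S/\Lambda$ for a discrete group $\Lambda$ of isometries.
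\end{proposition}
\begin{proof}
We first treat cones $\Y=\R^l\times C(\Sigma)$, for which $S=\R^n$ by scaling. We argue by downward induction on $l$. If $l\geq n-2$, then $\Y$ is $\R^n$ or $E$ by \eqref{eq:angle}.

Let $l\leq n-3$. Blow-ups at points outside $\R^l\times\{0\}$ split $\R^{l+1}$. So those which are cones are finite quotients of $\R^n$, by induction. A singular point outside $\mathcal S^{n-3}$ has $E$ as a tangent cone. By Lemma \ref{le:edge}, $Z\subset\mathcal S^{n-3}\cup(\R^l\times\{0\})$. Lemma \ref{le:develop} gives $\Y=\R^n/\Lambda$. Since $\Y$ is its own tangent cone at the vertex, we may take $\Lambda$ finite and linear.

For general $\Y\in\mathcal C$, the assumption on blow-ups in Lemma \ref{le:edge} now holds everywhere. Thus $Z\subset\mathcal S^{n-3}$, and Lemma \ref{le:develop} applies again.
\end{proof}

\subsection{Berger's theorem}

\begin{theorem}\label{thm:berger}
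Let $\X$ be an $\RCD(K,N)$ space of dimension $n\geq2$. Let $G$ be a holonomy group of $\X$, and suppose that $G^0$ acts irreducibly on $\R^n$. Then, up to conjugacy, at least one of the following holds:
\begin{itemize}
\item[\rm(a)] $G^0=SO(n)$ or $G^0=U(n/2)$.
\item[\rm(b)] $\Reg$ is an open convex Einstein manifold, whose restricted holonomy group is $SU(n/2)$, $Sp(n/4)$, $Sp(n/4)Sp(1)$, $G_2$ or $Spin(7)$.
\item[\rm(c)] $\Reg$ is an open convex locally symmetric manifold, either irreducible or flat.
\end{itemize}
If {\rm(a)} fails, all the conclusions of Theorem \ref{thm:structure} hold.

If $G^0$ is not transitive on the unit sphere and $\partial\X=\emptyset$, then $(\X,\sfd)$ is isometric to $S/\Lambda$. Here $S$ is a simply connected irreducible symmetric space of rank at least two, $G^0$ is the identity component of its isotropy group, and $\Lambda$ is a discrete group of isometries.
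\end{theorem}
\begin{proof}
Suppose that (a) fails. Then $G$ is elliptic by Lemma \ref{le:alg}(b). So Theorem \ref{thm:struct} applies, and $G$ is the closure of $\Hol(\Reg)$. The restricted holonomy group $H$ of $\Reg$ is normal in $G$. The summands of the local de Rham decomposition are the isotypic components of $\R^n$ under $H$, so the connected group $G^0$ preserves each of them. Hence $H$ is trivial or irreducible. Berger's theorem for $\Reg$, which does not require completeness, gives (b) or (c).

If $G^0$ is not transitive, then (a) and (b) are impossible, so (c) holds. By Lemma \ref{le:alg}(c), every plane rotation in $G$ has angle $\pi$. If also $\partial\X=\emptyset$, Proposition \ref{prop:orbifold} applies to $(\X,\sfd,\Ha^n)$ and gives $\X=S/\Lambda$.

If $S$ were flat, $\Lambda$ would be virtually abelian by Bieberbach's theorem. The group $G$ would be the closure of its linear part, so $G^0$ would be a torus. An irreducible torus is $SO(2)$, which is transitive. So $S$ is irreducible. The group $G$ preserves the curvature tensor, hence lies in the isotropy group of $S$, whose identity component is $H$. Thus $G^0=H$. The rank is at least two because $H$ is not transitive.
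\end{proof}

\appendix
\section{Groups containing plane rotations}

The following facts are elementary consequences of classical results. We include the proofs for completeness.

\begin{lemma}\label{le:alg}
Let $G\subset O(n)$ be closed, with $n\geq2$ and $G^0$ irreducible.
\begin{itemize}
\item[\rm(a)] There is no plane rotation in $SU(m)\subset SO(2m)$, in $Sp(k)Sp(1)\subset SO(4k)$ for $k\geq2$, in $G_2\subset SO(7)$, in $Spin(7)\subset SO(8)$ or in $Spin(9)\subset SO(16)$.
\item[\rm(b)] If $G$ is not elliptic, then $G^0$ is $SO(n)$ or is conjugate to $U(n/2)$.
\item[\rm(c)] If $G$ is elliptic and contains a plane rotation of angle $\vartheta\notin\pi\mathbb Z$, then $G^0$ is conjugate to $SU(n/2)$.
\end{itemize}
\end{lemma}
\begin{proof}
\textbf{(a)} A plane rotation in $U(m)$ has complex determinant different from $1$. The stabilizer of a unit vector in $G_2$ is $SU(3)$, and in $Spin(7)$ it is $G_2$. In $Spin(9)$ it is $Spin(7)$, acting on $\R\oplus\R^7\oplus\R^8$, faithfully on the last summand. Since a plane rotation fixes a vector, these three cases reduce successively to the first. An element of $Sp(k)Sp(1)$ has rotation angles $\vartheta_j\pm\phi$, $j=1,\dots,k$. If all but one of them vanish modulo $2\pi$ and $k\geq2$, then $2\phi$ vanishes, and so does the last angle.

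\smallskip\noindent\textbf{(b)} Let $J=e_1\wedge e_2\in\g$, with $e_1,e_2$ an orthonormal basis of a plane $P$. The map ${\rm ad}\,J$ vanishes on $\Lambda^2P\oplus\Lambda^2P^\perp$ and is a complex structure on $P\wedge P^\perp$. So $\g=\g_0\oplus\g_1$, where $\g_0$ and $\g_1$ are the intersections of $\g$ with these two spaces. As $\g_1$ is invariant under ${\rm ad}\,J$, we have $\g_1e_1=\g_1e_2=:V\subset P^\perp$.

Since $[\g_0,\g_1]\subset\g_1$, the space $P\oplus V$ is $\g$-invariant. By irreducibility $V=P^\perp$. Hence $\g e_1=e_1^\perp$, and $G^0$ is transitive on the sphere. By the classification of Montgomery--Samelson and Borel (see \cite[Chapter 7]{Bes}), $G^0$ is $SO(n)$, $U(n/2)$, or a subgroup of one of the groups in (a). The last case is impossible because $G^0$ contains $\exp(\R J)$.

\smallskip\noindent\textbf{(c)} Write the rotation as $\rho=\exp(\vartheta J)$, with $J=e_1\wedge e_2$. On $\mathfrak{so}(n)$ we have
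\[
{\rm Ad}\,\rho-{\rm Ad}\,\rho^{-1}=2\sin\vartheta\;{\rm ad}\,J.
\]
So $J$ normalizes $\g$. Then (b) applies to the compact connected group $G^0\exp(\R J)$. It contains $G^0$ as a normal subgroup of codimension one, which forces $G^0$ to be conjugate to $SU(n/2)$.
\end{proof}

\end{document}
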